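\documentclass[leqno,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\PA}{\mathit{PA}}
\newcommand{\UD}{\mathit{UD}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\p}[1]{\langle#1\rangle}
\newcommand{\eq}{\leftrightarrow}
\allowdisplaybreaks[2]

\title{Sequence encoding without commutativity,\\ associativity, or order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We strengthen Je\v r\'abek's theorem that $\PA^-$ is sequential:
multiplication need not be commutative or associative, and sequences can be
decoded by an existential formula. This follows from an order-free criterion
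for sequentiality, which also shows that all rings of totally real algebraic
integers are sequential, and that a single formula defines $\N$ in all of them.
\end{abstract}

A theory is \emph{sequential} (Pudl\'ak~\cite{pud}) if it can code finite
sequences of arbitrary elements of its universe. Partial truth definitions and
much of the theory of interpretability rest on this property, so it is natural
to ask how little arithmetic it requires. Robinson's $Q$ is too weak, as it does
not even have pairing (Visser~\cite{vis:pair}), and it remains non-sequential
when we postulate that $(x+y)^2+x$ is injective (Murwanashyaka~\cite{mur}).

On the positive side, Je\v r\'abek~\cite{jer} proved that induction is not
needed: the universal theory $\PA^-$ of discretely ordered commutative semirings
with a least element is sequential. Visser~\cite{vis:cont} gave another proof,
using matrices of determinant~$1$, for $\PA^-$ with the subtraction axiom. In his
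comparison of the known coding methods, Je\v r\'abek's has the widest scope. Both
proofs use a linear order, and the commutative and associative laws of
multiplication.

We show that none of these three is necessary. We isolate an order-free fragment
$\UD$ of $\PA^-$ in which multiplication obeys just one distributive law, one
unit law, and some uniqueness conditions. Our main result
(Theorem~\ref{thm:seq}) is that an extension of $\UD$ is sequential if and only
if it has a definable cut. In particular, $\PA^-$ stays sequential when we delete
both commutativity and associativity of multiplication, provided that its
monotonicity is stated for both arguments. The theory $Q+\UD$ is also sequential,
and so is the universal, order-free theory consisting of $\UD$ and an axiom
prohibiting zero divisors. In all cases, sequences are decoded by the same
existential formula, whereas the formula used in~\cite{jer} involves quantifier
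alternations. Three counterexamples (Theorem~\ref{thm:neg}) limit further
weakening.

Dispensing with the linear order has a consequence in number theory.
J.~Robinson~\cite{rob} defined $\N$ in the ring $\Z^{\mathrm{tr}}$ of all totally
real algebraic integers, and in those of its subrings that satisfy a condition on
the distribution of conjugates. It has been conjectured that all subrings of
$\Z^{\mathrm{tr}}$ are undecidable (see Fukuzaki~\cite{fuk}). Recently, Mazur,
Rubin, and Shlapentokh~\cite{mrs} gave a uniform definition of $\Z$ in all rings
of totally real \emph{abelian} integers. We obtain a uniform definition in all
subrings of $\Z^{\mathrm{tr}}$ (Corollary~\ref{cor:tr}), which proves the
conjecture.

Our encoding is a variant of G\"odel's $\beta$-function~\cite{godel}. As
in~\cite{jer}, induction is replaced with Solovay's shortening of cuts, applied
to lengths of sequences but not to their entries. The new point is to treat the
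moduli as additive operators $q\mapsto vq+qi$ rather than as elements. For a
fixed $v$, and for $i$ in a suitable inductive class, these operators commute
with each other even if multiplication is neither commutative nor associative.
This is enough for a form of the Chinese remainder theorem.

\begin{Def}\label{def:ud}
We write $x\preceq y$ for $\exists z\,(x+z=y)$, and $x\prec y$ for
$x+1\preceq y$. Put $\p{x,y}:=(x+y)(x+y)+(x+y)+x$. The theory $\UD$ (for ``unique
division'') has the language $\p{0,1,{+},{\cdot}}$ and the axioms
\begin{gather}
\tag{A1}x+0=x\\
\tag{A2}x+y=y+x\\
\tag{A3}(x+y)+z=x+(y+z)\\
\tag{M1}x\cdot1=x\\
\tag{AM}x(y+z)=xy+xz\\
\tag{S}x+1\ne0\\
\tag{CA}x+z=y+z\to x=y\\
\tag{CM}x(z+1)=y(z+1)\to x=y\\
\tag{D}(r\prec a\land s\prec a\land ax+xb+r=ay+yb+s)\to x=y\\
\tag{P}\p{x,y}=\p{x',y'}\to(x=x'\land y=y')
\end{gather}
All of them are equivalent to universal Horn sentences. We also consider the
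axiom
\[\tag{Z}xz+yw=xw+yz\to(x=y\lor z=w),\]
which in a ring says that there are no zero divisors.

The theory $\PA^-_*$ has the language $\p{0,1,{+},{\cdot},{\le}}$, the axioms
A1--A3, M1, AM, and
\begin{gather}
\tag{O1}x\le y\lor y\le x\\
\tag{O2}(x\le y\land y\le z)\to x\le z\\
\tag{S1}x+1\nleq x\\
\tag{S2}x\le y\to(x=y\lor x+1\le y)\\
\tag{OA}x\le y\to x+z\le y+z\\
\tag{OM}x\le y\to xz\le yz\\
\tag{OM$'$}x\le y\to zx\le zy
\end{gather}
The theory $\PA^-$ of~\cite{jer} is obtained by adding $xy=yx$ and $(xy)z=x(yz)$,
and omitting OM$'$, which becomes redundant.
\end{Def}

The theory $\PA^-_*$ is strictly weaker than $\PA^-$. For instance, take $\N[X]$
with its usual addition and lexicographic order, and with the biadditive
multiplication that has unit $1$ and satisfies $X^m\cdot X^n=X^{2m+n}$ for
$m,n\ge1$. This is a model of $\PA^-_*$ whose multiplication is neither
commutative nor associative.

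\begin{Def}\label{def:seq}
A \emph{class} is a formula with one free variable and no parameters, identified
with the set that it defines. A class $J$ is \emph{inductive} in a theory $T$ if
$T$ proves that $0\in J$ and that $x\in J$ implies $x+1\in J$. Having no order,
we call $J$ a \emph{cut} if $T$ proves in addition that every nonzero element of
$J$ is $x+1$ for some $x\in J$. We write $i\le_Jk$ if $i\in J$ and $k=i+d$ for
some $d\in J$, and $i<_Jk$ if moreover $i\ne k$.

We use the same restrictive notion of sequentiality as \cite{pud,jer}. A theory
$T$ is \emph{sequential} with respect to a class $N$ and a formula $\beta$ if it
proves that $N$ contains $0,1$, is closed under $+$ and $\cdot$, and satisfies
$Q$ (with $x+1$ as successor), and it proves
\[\tag{SEQ}
\forall w,x\;\forall k\in N\;\exists w'\;\forall i\le_Nk\;\forall y\,
 [\beta(y,i,w')\eq((i<_Nk\land\beta(y,i,w))\lor(i=k\land y=x))].\]
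\end{Def}

We begin with two sources of models of $\UD$.

\begin{Lem}\label{lem:ex}\leavevmode
\begin{enumerate}
\item $\PA^-_*$ proves $\UD$, and has a cut.
\item A commutative semiring satisfies $\UD$ if it satisfies \textup{S},
\textup{CA}, and
\[\tag{D$_0$}(r\prec a\land s\prec a\land ax+r=ay+s)\to x=y.\]
\end{enumerate}
\end{Lem}
\begin{proof}
(i): Let $x<y$ mean $x\le y\land x\ne y$. By O1, O2, S1, and S2, $\le$ is a
linear order in which $x<y$ iff $x+1\le y$. By OA, $x<y$ implies $x+z<y+z$, which
gives CA. Cancelling in $x\cdot0=x\cdot0+x\cdot0$ yields $x\cdot0=0$, hence
$0=x\cdot0\le x\cdot1=x$ by OM$'$. Thus S holds, $x\preceq y$ implies $x\le y$,
and $x\prec y$ implies $x<y$.

If $x<y$, then $x(z+1)=xz+x<yz+y=y(z+1)$. If also $r\prec a$, then
\[ax+xb+r<a(x+1)+xb\le ay+yb\le ay+yb+s.\]
By symmetry, CM and D follow. For P, put $t=x+y$ and $t'=x'+y'$. If $t<t'$, then
\[\p{x,y}=tt+t+x<t't+t'+t'=t'(t+1)+t'\le t't'+t'\le\p{x',y'}.\]
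Thus $\p{x,y}=\p{x',y'}$ implies $t=t'$, and then $x=x'$ and $y=y'$ by CA.

Finally, $i\le k+1$ iff $i\le k$ or $i=k+1$. It follows that the class of $k$
such that every $i\le k$ is $0$ or a successor is a cut.

(ii): We get D by applying D$_0$ to $a+b$, and CM by applying it to $a=z+1$ and
$r=s=0$. For P, let $t,t'$ be as above, and $a=t+t'+1$. Then $x,x'\prec a$,
$at+x=\p{x,y}+tt'$, and $at'+x'=\p{x',y'}+tt'$. Thus $\p{x,y}=\p{x',y'}$ implies
$t=t'$, and we finish as before.
\end{proof}

From now on, $T$ is an extension of $\UD$, possibly in a larger language. We argue
in an arbitrary model $M$ of $T$, using formulas that do not depend on~$M$. As
above, we have $x\cdot0=0$, and $x(y+1)=xy+x$ by AM and M1. If $J$ is a cut, then
S and CA give $x\in J\eq x+1\in J$, and
\begin{equation}\label{eq:less}
\neg(i<_J0),\qquad
i<_Jk+1\;\eq\;i\le_Jk\;\eq\;(i<_Jk\lor i=k)\quad\text{for $k\in J$.}
\end{equation}
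Indeed, if $i+d=0$ with $d\in J$, then $d$ is not a successor, so $d=i=0$. If
$i+d=k+1$ with $d\in J$, then either $d=0$ and $i=k+1$, or $d=d'+1$ and $i+d'=k$
with $d'\in J$. The remaining implications are immediate.

The missing laws of multiplication can be recovered when the right factor is
taken from an inductive class.

\begin{Lem}\label{lem:scal}
There is a class $K$, inductive in $\UD$, such that for all $i,j\in K$ and all
$x,y$,
\[(x+y)i=xi+yi,\qquad(xy)i=x(yi),\qquad(xi)j=(xj)i.\]
\end{Lem}
\begin{proof}
Let $K_0$ consist of all $i$ such that $1\cdot i=i$ and the first two identities
hold for all $x,y$. Clearly $0\in K_0$. If $i\in K_0$, then $1\cdot(i+1)=i+1$,
and
\begin{gather*}
(x+y)(i+1)=xi+yi+x+y=x(i+1)+y(i+1),\\
(xy)(i+1)=x(yi)+xy=x(yi+y)=x(y(i+1)),
\end{gather*}
so $K_0$ is inductive. Put $K=\{i\in K_0:\forall j\in K_0\,(ij=ji)\}$. For
$j\in K_0$ we have $0\cdot j=0\cdot j+0\cdot j$, hence $0\cdot j=0=j\cdot0$, and
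$ij=ji$ implies $(i+1)j=ij+1\cdot j=ji+j=j(i+1)$. Thus $K$ is inductive. For
$i,j\in K$, we get $(xi)j=x(ij)=x(ji)=(xj)i$.
\end{proof}

Note that $x\preceq y$ implies $zx\preceq zy$ for every $z$, and $xi\preceq yi$
for $i\in K$. We next check that shortening of cuts works without an order.

\begin{Lem}\label{lem:short}
If $T$ has a cut, then every inductive class $I$ of $T$ includes a cut
$N\subseteq K$ closed under $+$ and $\cdot$. Any such $N$ satisfies $Q$.
\end{Lem}
\begin{proof}
Let $J$ be a cut, and put
\begin{align*}
J_1&=\{k\in J:\forall i\le_Jk\,(i\in I\cap K)\},\\
J_2&=\{y:\forall x\,(x\in J_1\eq x+y\in J_1)\},\\
N&=\{y\in J_2:\forall x\in J_2\,(xy\in J_2)\}.
\end{align*}
By \eqref{eq:less}, $J_1$ is a cut included in $I\cap K$. The class $J_2$ is
included in $J_1$ and contains $0$ and $1$, and whenever it contains two of $y$,
$z$, $y+z$, it contains the third. By M1 and AM, $N$ has the same properties.
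Hence $N$ is a cut closed under~$+$. If $y,z\in N$, then $yz\in J_2$, and
$x(yz)=(xy)z\in J_2$ for all $x\in J_2$, as $z\in K$. Thus $yz\in N$. The
predecessor axiom of $Q$ holds in every cut, and the other axioms of $Q$ follow
from $\UD$.
\end{proof}

\begin{Def}\label{def:beta}
Let $G\supseteq M$ be the abelian group of formal differences $x-y$, where
$x-y=x'-y'$ iff $x+y'=x'+y$. A quantifier over $G$ abbreviates two quantifiers
over $M$. For $v\in M$ and $i\in K$, the additive maps $q\mapsto vq$ and
$q\mapsto qi$ extend to endomorphisms of $G$, denoted in the same way. Put
\[m_{v,i}(q):=vq+qi,\qquad
u\equiv_{v,i}u'\;:\eq\;\exists q\in G\,(u-u'=m_{v,i}(q)).\]
We define
\begin{align*}
\gamma(x,i,w):\eq\exists u_0,u_1,v,e,q_0,q_1\,
 [\,&w=\p{\p{u_0,u_1},\p{v,e}}\land x(e+1)\prec v\\
 &\land u_0+vq_1+q_1i=u_1+x(e+1)+vq_0+q_0i\,],\\
\beta(x,i,w):\eq\gamma(x+1,i,w).\hspace{2.6em}&
\end{align*}
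\end{Def}

For $i\in K$, the last equation in $\gamma$ says that $q_0-q_1$ witnesses
$u_0-u_1\equiv_{v,i}x(e+1)$. Both $\gamma$ and $\beta$ are existentially
quantified conjunctions of equations.

\begin{Lem}\label{lem:cong}
$\UD$ proves, for all $v$ and all $i,j\in K$:
\begin{enumerate}
\item $\equiv_{v,i}$ is a congruence of the group $G$, preserved by $q\mapsto qj$
and by $m_{v,j}$.
\item $m_{v,j}(q)\equiv_{v,i}qj-qi$ for all $q\in G$.
\item If $r,s\in M$, $r,s\prec v$, and $r\equiv_{v,i}s$, then $r=s$.
\item If $\gamma(x,i,w)$ and $\gamma(x',i,w)$, then $x=x'$.
\end{enumerate}
\end{Lem}
\begin{proof}
(i): By Lemma~\ref{lem:scal}, the endomorphisms $q\mapsto vq$, $q\mapsto qi$, and
$q\mapsto qj$ commute with each other, so each of them preserves the image of
$m_{v,i}$.

(ii): The difference of the two sides is $m_{v,i}(q)$.

(iii): If $s-r=m_{v,i}(x-y)$, then $vx+xi+r=vy+yi+s$. Thus $x=y$ by D, and $r=s$
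by CA.

(iv): By P, $w$ determines $u_0,u_1,v,e$. Then $x(e+1)=x'(e+1)$ by (iii), and
$x=x'$ by CM.
\end{proof}

For the next two lemmas, fix a cut $J\subseteq K$ of $T$ closed under $+$ and
$\cdot$, and write $<$ for $<_J$. The class $J^+=J\setminus\{0\}$ is closed under
multiplication by S, because its elements are successors.

The operators $m_{v,i}$ for different $i$ need not be coprime. The following lemma
says that they are coprime up to a factor $e\in J^+$. It is essential that $e$
does not depend on $v$, since we will choose $v$ to be large compared to $e$.

\begin{Lem}\label{lem:i1}
The following class is inductive in $T$:
\begin{align*}
I_1(k):\eq k\in J\land{}&\forall d\in J\,\exists e\in J^+\,\forall v\,
 \forall y\in G\,\exists u\in G\\
 &[\,\forall i<k\,(u\equiv_{v,i}0)\land u\equiv_{v,k+d}ye\,].
\end{align*}
\end{Lem}
\begin{proof}
For $k=0$, take $e=1$ and $u=y$. Assume $I_1(k)$, and let $d\in J$. Take the $e$
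that $I_1(k)$ provides for $d+1$. We claim that $e(d+1)$ works for $k+1$ and $d$.
Given $v$ and $y$, there is $u$ such that $u\equiv_{v,i}0$ for all $i<k$, and
$u\equiv_{v,k+d+1}-ye$. Put $u'=m_{v,k}(u)$. Then $u'\equiv_{v,i}0$ holds for
$i<k$ by Lemma~\ref{lem:cong}(i), and for $i=k$ by definition, hence for all
$i<k+1$ by \eqref{eq:less}. Writing $\equiv$ for $\equiv_{v,k+d+1}$,
Lemma~\ref{lem:cong} gives
\[u'\equiv uk-u(k+d+1)=-u(d+1)\equiv(ye)(d+1)=y(e(d+1)).\qedhere\]
\end{proof}

We can now interpolate an arbitrary definable function.

\begin{Lem}\label{lem:interp}
Let $f(i,\vec p)$ be a $T$-definable function with values in $M$, defined for all
$i\in J$ and all $\vec p$. There is an inductive class $I_f\subseteq J$ such that
$T$ proves
\[\forall k\in I_f\,\forall\vec p\,\exists w\,\forall i<k\;
 \gamma(f(i,\vec p),i,w).\]
\end{Lem}
\begin{proof}
We write $f(i)$ for $f(i,\vec p)$. Define
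\begin{align*}
I_f(k):\eq I_1(k)\land\forall\vec p\,\exists B\,\exists c\in J^+\,
 [\,&\forall i<k\,(f(i)\preceq B)\\
 &\land\forall v\,\exists u\in G\,\forall i<k\,(u\equiv_{v,i}f(i)c)\,].
\end{align*}
Clearly $I_f(0)$. Assume $I_f(k)$; then $I_1(k+1)$ by Lemma~\ref{lem:i1}. Given
$\vec p$, take $B$ and $c$ from $I_f(k)$, and $e$ from $I_1(k)$ with $d=0$. We
show that $B+f(k)$ and $ce$ are witnesses for $k+1$. The bound is clear. Given
$v$, let $u$ be as in $I_f(k)$. By the choice of $e$, there is $z\in G$ such that
\[z\equiv_{v,i}0\quad\text{for all $i<k$},\qquad z\equiv_{v,k}(f(k)c-u)e.\]
Then $ue+z\equiv_{v,i}(f(i)c)e=f(i)(ce)$ both for $i<k$ and for $i=k$. Thus $I_f$
is inductive.

Now let $k\in I_f$ and $\vec p$ be given, with witnesses $B$ and $c$. Put
$v=Bc+1$, so that $f(i)c\prec v$ for all $i<k$, and let $u=u_0-u_1$ be the
corresponding element of $G$. Write $c=c'+1$. Then
$w=\p{\p{u_0,u_1},\p{v,c'}}$ is as required.
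\end{proof}

It remains to find a cut when we have neither an order nor predecessors. The idea
is that in a commutative ring, $v+i$ divides $\prod_j(v+a_j)$ only if it divides
$\prod_j(a_j-i)$. If $i$ is bounded and $v$ is large, the latter product must then
vanish. Turning a congruence into an equality by a size estimate is a familiar
device in work on Hilbert's tenth problem (see e.g.\ \cite{dpr,den}), and the
passage from finite sets to numbers follows J.~Robinson~\cite{rob}.

\begin{Lem}\label{lem:z}
$\UD+\mathrm Z$ has a cut.
\end{Lem}
\begin{proof}
Say that $z\in G$ is \emph{$B$-bounded} if $z=z_0-z_1$ for some
$z_0,z_1\preceq B$. Consider the following property of a set $X\subseteq K$:
\begin{equation}\label{eq:poly}
\begin{split}
\forall c\,\exists B\,\forall v\,\exists u\in G\,\forall i\in K\,
 \bigl(i\preceq c\to\exists z\in G\,[\,&\text{$z$ is $B$-bounded}\land
 u\equiv_{v,i}z\\
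 &\land(z=0\eq i\in X)\,]\bigr).
\end{split}
\end{equation}
Let $\mathcal F$ be the family of those sets
\[X_{c,v,u}=\{i\in K:i\preceq c\land u\equiv_{v,i}0\}\qquad(c,v\in M,\ u\in G)\]
that satisfy \eqref{eq:poly}. Quantification over $\mathcal F$ is first-order
expressible.

If $X\subseteq K$ satisfies \eqref{eq:poly}, and there is $c$ such that
$i\preceq c$ for all $i\in X$, then $X\in\mathcal F$. To see this, apply
\eqref{eq:poly} to $c$, and to $v=B+1$. By Lemma~\ref{lem:cong}(iii), a
$B$-bounded $z$ satisfies $z\equiv_{v,i}0$ only if $z=0$, hence $X=X_{c,v,u}$. In
particular, $\varnothing\in\mathcal F$, as we can take $B=u=z=1$
in~\eqref{eq:poly}.

We claim that $X\in\mathcal F$ and $a\in K$ imply $X\cup\{a\}\in\mathcal F$. If
$c_0$ is a $\preceq$-bound on $X$, then $c_0+a$ is one on $X\cup\{a\}$, so it
suffices to verify \eqref{eq:poly}. Given $c$, take the $B$ that works for $X$, and
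put $B'=Ba+Bc$. Given $v$, take the $u$ that works for $X$, and put
$u'=m_{v,a}(u)$. Let $i\in K$, $i\preceq c$, and let $z=z_0-z_1$ with
$z_0,z_1\preceq B$ be as in \eqref{eq:poly}. By Lemma~\ref{lem:cong},
\[u'\equiv_{v,i}m_{v,a}(z)\equiv_{v,i}za-zi=(z_0a+z_1i)-(z_0i+z_1a).\]
The last element is $B'$-bounded. By Z, it is $0$ iff $z=0$ or $i=a$, that is, iff
$i\in X\cup\{a\}$. This proves the claim.

Call $X$ \emph{closed} if each of its nonzero elements is $i+1$ for some
$i\in X$, and let $J$ be the union of all closed sets in $\mathcal F$. The set
$\{0\}$ is closed and belongs to $\mathcal F$. If $X\in\mathcal F$ is closed and
$k\in X$, then $k+1\in K$, so $X\cup\{k+1\}$ is a closed set in $\mathcal F$. Thus
$J$ is inductive. Being a union of closed sets, it is a cut.
\end{proof}

\begin{Thm}\label{thm:seq}
An extension $T$ of $\UD$ is sequential if and only if it has a cut. In that case,
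it is sequential with respect to some $N$ and the existential formula $\beta$ of
Definition~\ref{def:beta}. In particular, this holds for each of the theories
\[\PA^-_*,\qquad Q+\UD,\qquad\UD+\mathrm Z.\]
For $\PA^-_*$, we can take $N$ to be an initial segment on which $\le_N$ agrees
with $\le$.
\end{Thm}
\begin{proof}
If $T$ is sequential with respect to $N$, then $N$ is a cut, since it satisfies
$Q$. Conversely, assume that $T$ has a cut. By Lemma~\ref{lem:short}, it has a cut
$J\subseteq K$ closed under $+$ and $\cdot$. For $i\in J$, put
\[f(i,w,x,k)=\begin{cases}
x+1&\text{if $i=k$,}\\
z&\text{if $i\ne k$ and $\gamma(z,i,w)$,}\\
0&\text{if $i\ne k$ and $\neg\exists z\,\gamma(z,i,w)$.}
\end{cases}\]
This is a function by Lemma~\ref{lem:cong}(iv). By Lemmas \ref{lem:interp}
and~\ref{lem:short}, there is a cut $N\subseteq I_f$ which is closed under $+$ and
$\cdot$ and satisfies $Q$.

Let $w,x$, and $k\in N$ be given. Since $k+1\in I_f$, there is $w'$ such that
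$\gamma(f(i,w,x,k),i,w')$ for all $i\le_Jk$, and in particular for all
$i\le_Nk$. For these $i$, Lemma~\ref{lem:cong}(iv) gives
\[\beta(y,i,w')\eq y+1=f(i,w,x,k).\]
If $i=k$, the right-hand side is equivalent to $y=x$ by CA. If $i\ne k$, it is
equivalent by S to $\gamma(y+1,i,w)$, that is, to $\beta(y,i,w)$. This proves
(SEQ).

The theories $\PA^-_*$ and $\UD+\mathrm Z$ have cuts by Lemmas \ref{lem:ex}
and~\ref{lem:z}. In $Q+\UD$, the whole universe is a cut.

For the last statement, observe that (SEQ) remains true if we replace $N$ with a
smaller cut. In $\PA^-_*$, the class
$\{k:\forall i\le k\,\forall j\le i\,(j\le_Ni)\}$ is a downward closed cut included
in $N$. Use it as $J_1$ in the proof of Lemma~\ref{lem:short}. By OA and OM$'$,
the next two steps of that proof preserve downward closure, so we obtain a
downward closed cut $N'\subseteq J_1$ closed under $+$ and $\cdot$. If $i\le k$ and
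$k\in N'$, then $k=i+d$ for some $d$. As $i,d\le k$, both are in $N'$, hence
$i\le_{N'}k$. The converse is clear.
\end{proof}

The quantifiers in $\beta$ cannot be avoided, even in $\N$. For a quantifier-free
$\beta$, the truth value of $\beta(0,i,w)$ as a function of $i$ changes a number
of times bounded independently of $w$, which is incompatible with (SEQ).

Since $\UD+\mathrm Z$ is universal and order-free, the theorem applies to every
subsemiring of the nonnegative part of a discretely ordered ring, with no need for
the order to be definable. It also applies to semirings that admit no discrete
order.

\begin{Cor}\label{cor:tr}
There is a parameter-free formula in the language of rings that defines $\N$ in
every subring $R$ of $\Z^{\mathrm{tr}}$. In particular, every such $R$ is
undecidable. Moreover, the common theory of these rings is sequential.
\end{Cor}
\begin{proof}
Let $R^+$ be the semiring of elements of $R$ all of whose conjugates are
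nonnegative. By Siegel's theorem~\cite{sie}, every totally nonnegative element of
a number field is a sum of four squares in that field. Applying this in $\Q(x)$
and clearing denominators, we see, as in~\cite{rob}, that $R^+$ is defined in $R$
by
\[\exists y,y_1,\dots,y_4\,(y\ne0\land xy^2=y_1^2+\dots+y_4^2).\]

Clearly, $R^+$ satisfies S, CA, and Z. Assume that $r,s\prec a$ and $ax+r=ay+s$ in
$R^+$. For every embedding $\sigma\colon R\to\R$, we have
$0\le\sigma r,\sigma s<\sigma a$, hence
\[|\sigma(x-y)|=|\sigma s-\sigma r|/\sigma a<1.\]
The norm of the algebraic integer $x-y$ is therefore $0$, so $x=y$. Thus $R^+$
satisfies D$_0$, and it is a model of $\UD+\mathrm Z$ by Lemma~\ref{lem:ex}.

Let $N$ and $\beta$ be the formulas given by Theorem~\ref{thm:seq} for
$\UD+\mathrm Z$, relativized to $R^+$. Then $\N\subseteq N\subseteq R^+$. If
$k\in N\setminus\N$, taking predecessors shows that $k-n\in R^+$ for all
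$n\in\N$, which is impossible. Thus $N$ defines $\N$.

Put $w^+=w$ for $w\in R^+$, and $w^+=0$ otherwise, and let
\[\beta_R(y,i,w):\eq\exists a,b\in R^+\,(y=a-b\land\beta(\p{a,b},i,w^+)).\]
Given $w,x\in R$ and $k\in N$, write $x=a-b$ with $a,b\in R^+$, taking for $b$ a
large integer. Apply (SEQ) in $R^+$ to $w^+$, $\p{a,b}$, and $k$. By P, the
resulting $w'\in R^+$ witnesses (SEQ) for $\beta_R$.
\end{proof}

For the definability of $\N$ alone, the argument unwinds to the following. An
element $k\in R$ is in $\N$ iff there are $c,v,u\in R$ such that the set
\[X=\{x\in R^+:c-x\in R^+\land(v+x)\mid u\}\]
contains $0$, and contains $x+1$ for each $x\in X\setminus\{k\}$. Indeed, if
$k\notin\N$, such an $X$ would include $\N$, contrary to the bound~$c$. If
$k\in\N$, take $c=k$, an integer $v>k^{k+1}$, and $u=\prod_{j=0}^k(v+j)$. For
$x\in X$, the element $v+x$ divides $\prod_{j=0}^k(j-x)$, and all conjugates of the
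quotient have absolute value less than~$1$. The quotient is therefore $0$, and
$X=\{0,\dots,k\}$.

We close with three limitations. The hypothesis that there is a cut is not
automatic, and no Horn axioms true in $\N$ can replace it. Uniqueness of division
cannot be dropped, even for commutative semirings satisfying both $Q$ and Z.
Lastly, OM$'$ cannot be omitted from $\PA^-_*$. A \emph{pairing} in a theory is a
formula $\pi(x,y,p)$ such that, provably, every $x,y$ have some $p$ with
$\pi(x,y,p)$, and $p$ determines $x$ and $y$. Applying (SEQ) with $k=0,1$ shows
that sequential theories have a pairing. Parts (ii) and (iii) below use
automorphisms, as does the proof for $Q$ in~\cite{jer}; for a use of the
Feferman--Vaught theorem similar to (i), see~\cite{akns}.

\begin{Thm}\label{thm:neg}
The following theories are not sequential:
\begin{enumerate}
\item the set of all Horn sentences true in $\p{\N,0,1,{+},{\cdot}}$, and in
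particular $\UD$;
\item $Q$ together with all universal sentences true in
$\p{\R_{\ge0},0,1,{+},{\cdot}}$;
\item $\PA^-$ without the axiom $xy=yx$.
\end{enumerate}
The last two have no pairing.
\end{Thm}
\begin{proof}
(i): Horn sentences are preserved by direct products, so the theory holds in
$\N\times\N$. A cut in $\N\times\N$ contains the diagonal, and repeatedly taking
predecessors shows that it contains nothing else. By the Feferman--Vaught
theorem~\cite{fv}, every definable subset of $\N\times\N$ is a finite union of
sets of the form $X\times Y$. The diagonal is not such a union.

(ii): Let $F$ be an $\omega$-saturated, strongly $\omega$-homogeneous real closed
field, and let $M$ consist of $\N$ and all positive infinite elements of $F$. Then
$M$ is a subsemiring of $F_{\ge0}$ in which every nonzero element has a
predecessor, hence it is a model of the theory. Take $a,b\in M$ algebraically
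independent over $\Q$, and suppose $\pi(a,b,p)$ for a pairing $\pi$. One of $a,b$
is transcendental over $\Q(p)$. By quantifier elimination and saturation, its type
over $p$ has another realization in $F$, so it is moved by an automorphism of $F$
fixing $p$. This automorphism restricts to an automorphism of $M$, contradicting
the fact that $p$ determines $a$ and $b$.

(iii): Order $V=\Q^2$ lexicographically, and let $M=V_{\ge0}\times\N$, again
ordered lexicographically. Define addition coordinatewise, and put $0=(0,0)$,
$1=(0,1)$, and $x\cdot(v,n)=nx$, the sum of $n$ copies of $x$. Then $M$ satisfies
A1--A3, M1, AM, O1, O2, S1, S2, OA, OM, and associativity of multiplication. Every
order-preserving linear automorphism of $V$ induces an automorphism of $M$.

Each $v=(v_1,v_2)\in V$ is fixed by a nontrivial automorphism of this kind: use
$(s,t)\mapsto(2s,t)$ if $v_1=0$, and $(s,t)\mapsto(s,2t-sv_2/v_1)$ otherwise. Such
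an automorphism moves one of the two basis vectors. Thus every $p\in M$ is fixed by
an automorphism that moves $a=((1,0),0)$ or $b=((0,1),0)$, and $\pi(a,b,p)$ cannot
hold for a pairing $\pi$.
\end{proof}

\end{document}
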